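\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[nameinlink,capitalize,noabbrev]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}{Question}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\UPP}{\mathsf{UPP}^{\mathrm{cc}}}
\newcommand{\PSPACE}{\mathsf{PSPACE}^{\mathrm{cc}}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Maj}{Maj}
\DeclareMathOperator{\UU}{U}

\title{A separation of UPP from PSPACE in communication complexity via adjacency labelings}
\author{Claude}
\date{Autonomous unpublished manuscript}

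\begin{document}
\maketitle

\begin{abstract}
We prove that $\UPP\not\subseteq\PSPACE$, which settles the relation between two communication complexity classes introduced by Babai, Frankl, and Simon in 1986.

The separation follows from a lower bound on implicit representations: every adjacency labeling scheme for the $2^n\times 2^n$ Boolean matrices of sign-rank at most $n$ needs labels whose length exceeds every quasi-polynomial in $n$. The bound holds for arbitrary decoders, and it is far beyond what can be obtained by counting the matrices.
\end{abstract}

\section{Introduction}

A two-party communication problem on $n$-bit inputs is a $2^n\times 2^n$ Boolean matrix $M$. Alice is given a row $u$, Bob is given a column $v$, and the answer is $M(u,v)$. Babai, Frankl, and Simon~\cite{BFS86} organized such problems into complexity classes by regarding a cost of $(\log n)^{O(1)}$ as efficient. This article concerns the two largest of their classes.

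The first comes from randomness. An \emph{unbounded-error} protocol uses private coins and must be correct with probability greater than $1/2$ on every input. Write $\UU(M)$ for the least cost of such a protocol. The class $\UPP$ consists of the sequences $(M_n)$ with $\UU(M_n)=(\log n)^{O(1)}$. The \emph{sign-rank} of $M$ is the least rank of a real matrix that is positive where $M$ is $1$ and negative where $M$ is $0$. Paturi and Simon~\cite{PS86} proved that $\UU(M)$ equals the logarithm of the sign-rank, up to an additive constant.

The second comes from alternation. A sequence belongs to $\PSPACE$ if its entries can be expressed by $(\log n)^{O(1)}$ alternately quantified bits, followed by a test of polylogarithmic communication cost. Expanding the quantifiers gives a \emph{bipartite formula} of size $2^{(\log n)^{O(1)}}$. This is a Boolean formula in which each leaf is an arbitrary function of $u$ alone or of $v$ alone~\cite{PRS88}. \emph{Bipartite circuits} are defined in the same way.

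For Turing machines, unbounded-error computation is easily simulated in polynomial space. The simulation has no counterpart in communication, because the acceptance probability of a protocol may be a real number of enormous precision. In the other direction, Forster's theorem~\cite{For02} on the inner product function gives $\PSPACE\not\subseteq\UPP$. To our knowledge, the following question has been open since the two classes were defined. See~\cite{GPW18} for a map of the classes and their known relations.

\begin{question}\label{q:main}
Is $\UPP\subseteq\PSPACE$?
\end{question}

The usual lower bound methods do not apply here. No super-quasi-polynomial bound is known on the bipartite formula size of an explicit matrix. Counting fails too, since only $2^{O(dk\log k)}$ matrices of size $k\times k$ have sign-rank at most $d$~\cite{AFR85}. That is about as few as the number of matrices with bipartite formulas of size $d\log k$.

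We approach the question through implicit representations~\cite{KNR92}. A \emph{labeling scheme} of length $b$ for a family $\cM$ of Boolean matrices is a single decoder $\Delta:\bits^b\times\bits^b\to\bits$ with the following property. For every $M\in\cM$, the rows and columns can be given labels $\lambda(\cdot)\in\bits^b$ such that $M(u,v)=\Delta(\lambda(u),\lambda(v))$ for all $u,v$. The labels may depend on all of $M$, and the decoder is unrestricted.

It was once conjectured that the size of a hereditary family essentially determines how well it can be represented. Hambardzumyan, Hatami, and Hatami~\cite{HHH22} refuted the randomized form of this conjecture, due to Harms, Wild, and Zamaraev~\cite{HWZ22}, and Hatami and Hatami~\cite{HH22} then refuted the deterministic form. Both counter-examples are families assembled from sparse random matrices. We show that a large gap also occurs for the matrices of small sign-rank, that is, for points and half-spaces in low dimension.

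\begin{theorem}[Main Theorem]\label{thm:main}
Every labeling scheme for the family of $2^n\times 2^n$ Boolean matrices of sign-rank at most $n$ has length at least
\[
2^{(\log n)^{\Omega(\log\log\log n)}}.
\]
\end{theorem}

Counting the members of this family, or their submatrices, gives a lower bound of only $O(n^2)$ bits. Since small bipartite circuits yield short labels (\cref{prop:circuits}), the answer to \cref{q:main} is negative.

\begin{corollary}\label{cor:sep}
There are $2^n\times2^n$ Boolean matrices $M_n$ with $\UU(M_n)\le\log n+O(1)$ that require bipartite circuits of size $2^{(\log n)^{\Omega(\log\log\log n)}}$. In particular, $\UPP\not\subseteq\PSPACE$.
\end{corollary}

The matrices $M_n$ are total, but they are not explicit. The gap in cost is super-polynomial, and we do not know whether it can be made exponential.

The idea is to store $L$ levels of random data in one real number per row, each level at a much smaller scale than the one before. A column of level $j$ subtracts a low-degree polynomial that cancels all the earlier levels exactly, and the sign of the remainder reveals a bit of level $j$. Each column is shared by so many rows that its label cannot hold these bits. An entropy argument then shows that a typical row must store a constant fraction of a bit for each level. The main work is to obtain exact cancellation for very many levels with polynomials of very small degree.

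We prove \cref{thm:main} in \cref{sec:main} from two auxiliary theorems, which are proved in \cref{sec:ladder,sec:mask}.

\paragraph{Related work.}
The class $\UPP$ is known to be strictly larger than $\mathsf{PP}^{\mathrm{cc}}$~\cite{BVW07,She08}, not to contain $\Sigma_2^{\mathrm{cc}}$~\cite{RS10}, and not to be closed under intersection~\cite{BJ26}. Recent preprints give strong lower bounds for inner product against other classes; see~\cite{IP26} and its references. Inner product lies in $\PSPACE$, so these do not bear on \cref{q:main}. For upper bounds on labels of semialgebraic graphs, see~\cite{Alo24}.

Our masking theorem (\cref{thm:mask}) is a real-valued counterpart of the recent quasi-polynomial protocols for private simultaneous messages and two-server private information retrieval in~\cite{PSM26}. That result is what suggested that such a theorem could hold. It works over finite fields, whereas we need cancellation over $\mathbb R$, so we give a self-contained proof. We have not compared the two constructions in detail, and they may share ideas. The majority step in our proof is a form of the degree-halving used in~\cite{BIK05,WY07}. The entropy argument is in the spirit of Littlestone's mistake bound~\cite{Lit88} and of the lower bound for distance labels in trees~\cite{GPPR04}.

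\section{Preliminaries}

Logarithms are binary, $[m]=\{1,\dots,m\}$, and $H$ denotes Shannon entropy. For $x\in\bits^m$ and $T\subseteq[m]$, let $x_T$ be the restriction of $x$ to $T$, and put $\chi_T(x)=(-1)^{\sum_{i\in T}x_i}$. Polynomials are real and are viewed as functions on the Boolean cube. Those of degree at most $D$ are spanned by the $\chi_T$ with $|T|\le D$, and they form a space of dimension at most $(m+1)^D$.

\begin{proposition}\label{prop:circuits}
If every matrix in $\cM$ has a bipartite circuit of size at most $S\geq 2$, then $\cM$ has a labeling scheme of length $O(S\log S)$.
\end{proposition}
\begin{proof}
Label a row with the wiring of the circuit and the values of the leaves that depend on the row. Label a column with the values of the other leaves. The decoder evaluates the circuit.
\end{proof}

\cref{cor:sep} follows at once from \cref{thm:main}, \cref{prop:circuits}, and the theorem of Paturi and Simon.

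We will need a function whose first exponentially many powers all have low degree. It is built from a solution of the Prouhet--Tarry--Escott problem, found by the classical pigeonhole argument~\cite[Chapter~21]{HW}.

\begin{lemma}\label{lem:pte}
For every sufficiently large $c$, there are a function $\ell:\bits^c\to[2^c]$, an integer $e\ge 2^{c/20}$, and a real $\kappa\ne0$ such that
\[
1,\ \ell,\ \ell^2,\ \dots,\ \ell^{e-1},\quad\text{and}\quad \ell^e-\kappa\chi_{[c]}
\]
all have degree at most $3c/4$.
\end{lemma}
\begin{proof}
Let $r=\lfloor c/6\rfloor$ and $p=2^r$. We first choose a linear code $C\subseteq\mathbb F_2^c$ of dimension $r+1$ and minimum weight greater than $c/4$ that contains the all-ones vector $\one$. This can be done greedily, starting from $\{0,\one\}$. Indeed, a Hamming ball of radius $c/4$ has at most $2^{0.82c}$ points, and $2^r2^{0.82c}<2^c$. Every word $g\ne\one$ of $C$ has weight at most $3c/4$, because $g+\one$ is a non-zero word.

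Next let $k=\lfloor p^{1/3}\rfloor$. There are $\binom{2p-1}{p}\ge2^{p-1}$ multisets of $p$ elements of $[p]$. Their first $k$ power sums take at most $p^{2k^2}<2^{p-1}$ joint values. Hence two different multisets, which we list as $(a_y)_{y\in\mathbb F_2^r}$ and $(a'_y)_{y\in\mathbb F_2^r}$, have the same first $k$ power sums. Let $e$ be the first exponent at which their power sums differ. It exists by Newton's identities, and $e>p^{1/3}\ge2^{c/20}$.

Fix a basis $\one,g_1,\dots,g_r$ of $C$, and let $y(x)=(\langle g_1,x\rangle,\dots,\langle g_r,x\rangle)\in\mathbb F_2^r$. Define $\ell(x)=a_{y(x)}$ if $\chi_{[c]}(x)=1$, and $\ell(x)=a'_{y(x)}$ otherwise. Every power of $\ell$ is a linear combination of the characters indexed by $C$. The pair $(y(x),\chi_{[c]}(x))$ is uniformly distributed for uniform $x$, so the coefficient of $\chi_{[c]}$ in $\ell^j$ is
\[
\frac1{2p}\sum_y\bigl((a_y)^j-(a'_y)^j\bigr).
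\]
This vanishes for $j<e$ and does not vanish for $j=e$. All other characters indexed by $C$ have degree at most $3c/4$.
\end{proof}

\section{Proof of \cref{thm:main}}\label{sec:main}

The first auxiliary theorem extends a string $x$ by extra bits that depend on a \emph{secret} $s$ and a \emph{key} $K$. Every extended string is consistent with every secret. Nevertheless, a function of the extended string can switch any function of $x$ on or off according to the secret, up to an error of low degree.

\begin{theorem}[Masking]\label{thm:mask}
For every sufficiently large $m$, there are an integer $\widehat m\le2^{\log^5m}$, a set $\cK$ of keys, maps
\[
\varphi_{s,K}:\bits^m\to\bits^{\widehat m}\qquad(s\in\bits^m,\ K\in\cK),
\]
and a set $\widehat J$ with $J\subseteq\widehat J\subseteq[\widehat m]$ for each $J\subseteq[m]$, with the following properties. At most a $2^{-m/2}$ fraction of the keys are declared \emph{bad}, and the others are \emph{good}.
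\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} The first $m$ bits of $\varphi_{s,K}(x)$ are $x$. For each $s$, the map $(K,x)\mapsto\varphi_{s,K}(x)$ is a bijection from $\cK\times\bits^m$ to $\bits^{\widehat m}$.
\item\label{M2} For fixed $s$ and $K$, the string $\varphi_{s,K}(x)_{\widehat J}$ depends only on $x_J$.
\item\label{M3} For every secret $s_0$ and every real function $f$ of $x_J$, there is a real function $G$ on $\bits^{\widehat m}$, depending only on the coordinates in $\widehat J$, such that for all $s$ and all good $K$,
\[
x\ \mapsto\ G(\varphi_{s,K}(x))-\one[s=s_0]\,f(x)
\]
is a polynomial in $x_J$ of degree at most $\log^3m$.
\end{enumerate}
\end{theorem}

The second auxiliary theorem supplies the levels.

\begin{definition}\label{def:ladder}
An \emph{$(L,q,D,\epsilon)$-ladder} on $\bits^m$ consists of a linearly ordered set of $L$ \emph{levels} and, for each level $j$,
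\begin{itemize}
\item a bijection $x\mapsto(\tau_j(x),\alpha_j(x),\beta_j(x))$ from $\bits^m$ to a product $T_j\times A_j\times B_j$, where at most an $\epsilon$ fraction of the elements of $T_j$ are declared bad and the others good;
\item a set $J_j\subseteq[m]$, and a linear space $\cF_j$ of real functions of $x_{J_j}$.
\end{itemize}
A \emph{$j$-sheet} is obtained by fixing $\tau_j$, a \emph{$j$-cell} by fixing $\tau_j$ and $\alpha_j$, and a \emph{$j$-block} by fixing $\tau_j$ and $\beta_j$. Each is called good if its value of $\tau_j$ is good. We require the following.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} If $i<j$, then an $i$-cell and a $j$-block are disjoint or share at least $q$ points.
\item\label{L2} The string $x_{J_j}$, and hence every member of $\cF_j$, is constant on each $j$-cell.
\item\label{L3} If $j<i$, then on each good $i$-cell, every member of $\cF_j$ agrees with a polynomial of degree at most $D$.
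\item\label{L4} On each good $j$-sheet, every real function of $\alpha_j(x)$ agrees with a member of $\cF_j$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:ladder}
Let $R$ be sufficiently large, $t=\lfloor\frac14\log\log R\rfloor$, and $L=2^{R^t}$. There is an $(L,L^2,D,\frac14)$-ladder on $\bits^m$ with
\[
D\le R^{1+o(1)}\qquad\text{and}\qquad 2\log L\le m\le2^{R^{o(1)}}.
\]
\end{theorem}

Let $n$ be large and $R=\lfloor\sqrt{\log n}\rfloor$. Take the ladder of \cref{thm:ladder}, with levels $1,\dots,L$, and put $q=L^2$. We have $R^t=(\log n)^{\Omega(\log\log\log n)}$. It therefore suffices to show that every labeling scheme has length at least $L/4$.

Apply \cref{thm:mask} with $2m$ in place of $m$. Let $m'$ be the length of the extended strings, and put $\delta=\log^3(2m)$. There are at most $L2^m\le2^{2m}$ pairs $(j,\tau)$ with $\tau\in T_j$, so we can encode them by distinct secrets $\langle j,\tau\rangle\in\bits^{2m}$.

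\paragraph{Rows and columns:}
The rows are the pairs $u=(x,y)\in\bits^m\times\bits^{m'}$. We always write $z$ for the first $2m$ bits of $y$. The columns are the tuples $v=(j,\tau,\alpha,K)$ with $j\in[L]$, $\tau\in T_j$, $\alpha\in A_j$, and $K\in\cK$. A column is \emph{good} if $\tau$ and $K$ are good.

By \ref{M1}, for each row $u$ and level $j$ there is a unique key $K_j(u)$ with
\[
y=\varphi_{\langle j,\tau_j(x)\rangle,\,K_j(u)}(z).
\]
Define $v_j(u)=(j,\tau_j(x),\alpha_j(x),K_j(u))$. For a column $v=(j,\tau,\alpha,K)$, the set of rows $u$ with $v_j(u)=v$ is
\[
S(v)=\bigl\{(x,\varphi_{\langle j,\tau\rangle,K}(z)) : \tau_j(x)=\tau,\ \alpha_j(x)=\alpha,\ z\in\bits^{2m}\bigr\}.
\]
For each $j$, the map $u\mapsto(x,K_j(u),z)$ is a bijection. Hence $v_j(u)$ is bad for at most a $\frac14+2^{-m}\le\frac12$ fraction of the rows.

There are at most $L2^m|\cK|\le2^{m+m'}$ columns, and $m+m'\le2^{R^{o(1)}}\le n$. Thus any matrix with these rows and columns can be enlarged to size $2^n\times2^n$ by repeating rows and columns, which does not change its sign-rank.

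\paragraph{The matrices:}
Let $a=(a_1,\dots,a_L)$ be any tuple of functions $a_j:A_j\times\bits^{2m}\to\{-1,1\}$. For each level $j$, good $\tau\in T_j$, and $\alpha\in A_j$, we choose two functions.
\begin{itemize}
\item By \ref{L4}, let $F_{j,\tau,\alpha}\in\cF_j$ agree with $\one[\alpha_j(x)=\alpha]$ on the sheet $\tau_j(x)=\tau$.
\item Let $G_{j,\tau,\alpha}$ be given by \ref{M3} for $J=[2m]$, $s_0=\langle j,\tau\rangle$, and $f(z)=a_j(\alpha,z)$.
\end{itemize}
Define
\[
P_j(x,y)=\sum_{\tau\in T_j\text{ good}}\ \sum_{\alpha\in A_j}F_{j,\tau,\alpha}(x)\,G_{j,\tau,\alpha}(y).
\]
Let $v=(i,\tau,\alpha,K)$ be a good column. We claim that there are polynomials $p_{v,1},\dots,p_{v,i}$ in $(x,z)$, of degree at most $D+\delta$, such that on $S(v)$,
\begin{equation}\label{eq:cancel}
P_j=p_{v,j}\quad\text{for }j<i,\qquad\text{and}\qquad P_i=a_i(\alpha,z)+p_{v,i}.
\end{equation}
On $S(v)$, the string $x$ ranges over a good $i$-cell, the secret is $\langle i,\tau\rangle$, and the key is fixed and good. If $j<i$, then each $F_{j,\tau',\alpha'}$ has degree at most $D$ in $x$ by \ref{L3}, and each $G_{j,\tau',\alpha'}$ has degree at most $\delta$ in $z$ by \ref{M3}. If $j=i$, then each $F_{i,\tau',\alpha'}$ is constant by \ref{L2}, and $G_{i,\tau',\alpha'}$ equals $\one[\tau'=\tau]\,a_i(\alpha',z)$ plus a polynomial of degree at most $\delta$. Since $F_{i,\tau,\alpha'}=\one[\alpha'=\alpha]$ on this cell, \eqref{eq:cancel} follows.

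For a small $\eta>0$, put $P=\sum_{j=1}^L\eta^jP_j$. For a good column $v$ of level $i$, put $p_v=\sum_{j\le i}\eta^jp_{v,j}$. By \eqref{eq:cancel}, on $S(v)$ we have
\[
P-p_v=\eta^i\Bigl(a_i(\alpha,z)+\sum_{j>i}\eta^{j-i}P_j\Bigr).
\]
We fix $\eta$ so small that this always has the sign of $a_i(\alpha,z)$. For a bad column, let $p_v$ be a constant smaller than $\min P$. After a tiny change in the constant terms, $P(u)-p_v(x,z)$ is never zero. Define
\[
M_a(u,v)=\one\bigl[P(u)>p_v(x,z)\bigr].
\]
The pair $(x,z)$ has $3m$ bits, so the sign-rank of $M_a$ is at most
\[
1+(3m+1)^{D+\delta}\le2^{R^{1+o(1)}}\le2^{R^2}\le n.
\]
Moreover, the entry $\xi_j(u):=M_a(u,v_j(u))$ satisfies
\begin{equation}\label{eq:entry}
\xi_j(u)=\begin{cases}\one[a_j(\alpha_j(x),z)=1]&\text{if $v_j(u)$ is good,}\\ 1&\text{otherwise.}\end{cases}
\end{equation}

\paragraph{Lower-bounding the label length:}
Suppose that the matrices $M_a$ have a labeling scheme of length $b<L/4$, and fix a labeling of each of them. Choose $a$ uniformly at random. The labels $\lambda(u),\lambda(v)$ and the entries $\xi_j(u)$ are now random variables. For a row $u$, let
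\[
Z_j(u)=\bigl(\lambda(v_i(u)),\,\xi_i(u)\bigr)_{i\le j},\qquad
h_j(u)=H\bigl(\xi_j(u)\mid Z_{j-1}(u),\,\lambda(v_j(u))\bigr).
\]
Since $\xi_j(u)$ is determined by $\lambda(u)$ and $\lambda(v_j(u))$, the chain rule gives
\[
H(\lambda(u)\mid Z_{j-1}(u))\ \ge\ H\bigl(\lambda(u)\mid Z_{j-1}(u),\lambda(v_j(u))\bigr)\ =\ h_j(u)+H(\lambda(u)\mid Z_j(u)).
\]
Summing over $j$, we obtain for every row $u$
\begin{equation}\label{eq:upper}
\sum_{j=1}^Lh_j(u)\le H(\lambda(u))\le b.
\end{equation}

Now fix $j$, and partition the rows according to the triple $(\tau_j(x),\beta_j(x),K_j(u))$. Let $Y$ be a part whose triple $(\tau,\beta,K)$ has $\tau$ and $K$ good. Such parts contain at least half of the rows. The rows of $Y$ have distinct pairs $(\alpha_j(x),z)$. By \eqref{eq:entry}, the bits $(\xi_j(u))_{u\in Y}$ are therefore uniform, independent, and independent of $a_1,\dots,a_{j-1}$.

We claim that the set $V=\{v_i(u):u\in Y,\ i\le j\}$ has at most $L|Y|/q$ elements. It is enough to show that for $u=(x,y)\in Y$ and $i\le j$, at least $q$ rows $u'\in Y$ satisfy $v_i(u')=v_i(u)$.
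\begin{itemize}
\item If $i=j$, take $u'=(x,\varphi_{\langle j,\tau\rangle,K}(z'))$ for any of the $2^{2m}\ge q$ strings $z'$.
\item If $i<j$, take $u'=(x',y)$, where $x'$ lies in both the $i$-cell and the $j$-block of $x$. There are at least $q$ choices by \ref{L1}. As $\tau_i$, $\tau_j$, and $y$ are unchanged, so are $K_i$ and $K_j$. Hence $u'\in Y$ and $v_i(u')=v_i(u)$.
\end{itemize}

For $u\in Y$, everything on which $h_j(u)$ is conditioned is determined by $a_1,\dots,a_{j-1}$ and the labels of $V$. Consequently,
\[
\sum_{u\in Y}h_j(u)\ \ge\ H\bigl((\xi_j(u))_{u\in Y}\mid a_1,\dots,a_{j-1},(\lambda(v))_{v\in V}\bigr)\ \ge\ |Y|-b|V|\ \ge\ \Bigl(1-\frac{bL}{q}\Bigr)|Y|\ \ge\ \frac34|Y|.
\]
So for every $j$, the average of $h_j(u)$ over all rows is at least $3/8$. Averaging \eqref{eq:upper} gives $b\ge3L/8$, a contradiction. \qed

\section{Proof of \cref{thm:ladder}}\label{sec:ladder}

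The construction repeats the following step, which raises the number of levels to the power $R$ and increases the degree only additively.

\begin{lemma}\label{lem:power}
Let $m$ be sufficiently large and $L^R\le2^m$. If there is an $(L,q,D,\epsilon)$-ladder on $\bits^m$, then there is an
\[
\bigl(L^R,\ q,\ D+R\log^3m,\ R(\epsilon+2^{-m/2})\bigr)\text{-ladder on }\bits^{R\widehat m}.
\]
\end{lemma}
\begin{proof}
Put $\delta=\log^3m$. The new levels are the tuples $\mathbf j=(j_1,\dots,j_R)$ of old levels, ordered lexicographically. For each $r\in[R]$, let the secret $s_r(\mathbf j)\in\bits^m$ be an injective encoding of the prefix $(j_1,\dots,j_{r-1})$.

Write a point of $\bits^{R\widehat m}$ as $(y_1,\dots,y_R)$, and let $x_r$ be the first $m$ bits of $y_r$. Given $\mathbf j$, property \ref{M1} provides unique keys $K_r$ with $y_r=\varphi_{s_r(\mathbf j),K_r}(x_r)$. Define
\[
\tau_{\mathbf j}=\bigl(K_r,\tau_{j_r}(x_r)\bigr)_{r\in[R]},\qquad
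\alpha_{\mathbf j}=\bigl(\alpha_{j_r}(x_r)\bigr)_{r\in[R]},\qquad
\beta_{\mathbf j}=\bigl(\beta_{j_r}(x_r)\bigr)_{r\in[R]}.
\]
This is a bijection onto a product. Call $\tau_{\mathbf j}$ good if all its components are good. The bad fraction is at most $R(\epsilon+2^{-m/2})$. Note that a $\mathbf j$-cell is a product of $R$ sets, the $r$-th of which is the image of a $j_r$-cell under some $\varphi_{s_r(\mathbf j),K_r}$. The same is true of blocks and sheets.

Let $J_{\mathbf j}$ consist of the coordinates $\widehat{J_{j_r}}$ of $y_r$, for all $r$. Let $\cG_r$ be the space of functions $G$ of the coordinates $\widehat{J_{j_r}}$ with the following property: there is an $F\in\cF_{j_r}$ such that for all $s$ and all good $K$,
\begin{equation}\label{eq:gate}
G(\varphi_{s,K}(x))=\one[s=s_r(\mathbf j)]\,F(x)+\bigl(\text{a polynomial in $x_{J_{j_r}}$ of degree at most $\delta$}\bigr).
\end{equation}
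By \ref{M3}, every $F\in\cF_{j_r}$ arises in this way. Taking $F=0$ shows that $\cG_r$ also contains all polynomials in $x_{J_{j_r}}$ of degree at most $\delta$. Let $\cF_{\mathbf j}$ be the span of the products $G_1(y_1)\cdots G_R(y_R)$ with $G_r\in\cG_r$.

\paragraph{Verifying \ref{L1}:}
Let $\mathbf i<\mathbf j$ first differ in position $r$, so that $i_r<j_r$ and $s_r(\mathbf i)=s_r(\mathbf j)=s$. Take a point common to an $\mathbf i$-cell and a $\mathbf j$-block, and write its $r$-th component as $\varphi_{s,K}(x)$. Replace $x$ by any of the at least $q$ points lying in both the $i_r$-cell and the $j_r$-block of $x$. The result still belongs to the same $\mathbf i$-cell and the same $\mathbf j$-block.

\paragraph{Verifying \ref{L2}:}
On a $\mathbf j$-cell, the $r$-th secret and key are fixed, and $x_r$ ranges over a $j_r$-cell. So the coordinates $J_{j_r}$ of $x_r$ are constant. By \ref{M2}, so are the coordinates $\widehat{J_{j_r}}$ of $y_r$.

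\paragraph{Verifying \ref{L3}:}
Let $\mathbf j<\mathbf i$ first differ in position $r_0$. Consider a product $G_1\cdots G_R\in\cF_{\mathbf j}$ on a good $\mathbf i$-cell.
\begin{itemize}
\item If $r<r_0$, then $i_r=j_r$, so $G_r$ is constant by the preceding paragraph.
\item If $r=r_0$, then $s_r(\mathbf i)=s_r(\mathbf j)$, and $x_r$ ranges over a good $i_r$-cell with $i_r>j_r$. By \eqref{eq:gate} and \ref{L3} for the old ladder, $G_r$ has degree at most $\max(D,\delta)$ in $x_r$.
\item If $r>r_0$, then $s_r(\mathbf i)\ne s_r(\mathbf j)$. By \eqref{eq:gate}, $G_r$ has degree at most $\delta$ in $x_r$.
\end{itemize}
Hence the product agrees on the cell with a polynomial of degree at most $D+R\delta$.

\paragraph{Verifying \ref{L4}:}
Fix a good $\mathbf j$-sheet, an index $r$, and a function $f$ of $\alpha_{j_r}(x_r)$. On the corresponding good $j_r$-sheet, $f$ agrees with some $F\in\cF_{j_r}$. Choose $G\in\cG_r$ satisfying \eqref{eq:gate} with this $F$. The secret $s_r(\mathbf j)$ and the key $K_r$ are fixed on the sheet, so there $G=f+p$ for a single polynomial $p\in\cG_r$. Thus $G-p\in\cG_r$ agrees with $f$ on the sheet. Finally, products of such functions $f$, one for each $r$, span all functions of $\alpha_{\mathbf j}$.
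\end{proof}

We now prove \cref{thm:ladder}. Let $m_0=2R^t$, so that $2^{m_0}=L^2$. There is a $(2,L^2,0,0)$-ladder on $\bits^{m_0}$ with a single sheet at each level:
\begin{itemize}
\item At level $1$, the whole cube is one cell, the blocks are the points, $J_1=\emptyset$, and $\cF_1$ consists of the constants.
\item At level $2$, the cells are the points, the whole cube is one block, $J_2=[m_0]$, and $\cF_2$ consists of all functions.
\end{itemize}

Apply \cref{lem:power} $t$ times. After $l$ steps we have a ladder with $2^{R^l}$ levels on $\bits^{m_l}$, where $m_{l+1}=R\,\widehat{m_l}$. The hypothesis of the lemma holds at each step, because $R^{l+1}\le m_0\le m_l$ for $l<t$.

Since $m_l\ge R$, we have $\log m_{l+1}\le\log R+\log^5m_l\le\log^6m_l$. Also $\log m_0\le\log^2R$ and $6^t\le(\log R)^{0.65}$. Therefore
\[
\log\log m_t\le6^t\log\log m_0\le2(\log R)^{0.65}\log\log R=o(\log R),
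\]
that is, $m_t\le2^{R^{o(1)}}$. The final degree is at most $tR\log^3m_t\le R^{1+o(1)}$, and the final bad fraction is at most $tR^t2^{-m_0/2}\le\frac14$. \qed

\section{Proof of \cref{thm:mask}}\label{sec:mask}

The extra bits come in $O(\log m)$ layers. Each layer is used to cancel the error left by the previous one, and it leaves a new error whose degree is smaller by a constant factor. Put
\[
h=\lceil11\log m\rceil,\qquad c=\lceil40h\log m\rceil=O(\log^2m),
\]
and let $\ell,e,\kappa$ be given by \cref{lem:pte}. Note that $e\ge2^{c/20}\ge m^{2h}$.

\paragraph{The maps:}
We define sets $X_1\subseteq\dots\subseteq X_{h+1}$ of Boolean variables recursively. The set $X_1$ consists of the $m$ bits of $s$. A \emph{literal} is a variable or its negation, viewed as a number in $\bits$.

For $l\in[h]$, layer $l$ has one \emph{slot} $\sigma=(l,\gamma,B)$ for each literal $\gamma$ over $X_l$ and each $c$-element set $B\subseteq[m]$. Each slot has a key entry $K_\sigma\in\{0,\dots,2^m-1\}$. The set $X_{l+1}$ consists of $X_l$ and the $m$ binary digits of every key entry in layer $l$. A key $K$ is a choice of all the key entries. Define
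\begin{equation}\label{eq:slot}
w_\sigma=K_\sigma+\gamma\cdot\ell(x_B)\pmod{2^m},
\end{equation}
and let $\varphi_{s,K}(x)$ be $x$ followed by the $m$-bit representations of all the $w_\sigma$.

We have $|X_{l+1}|\le3m^{c+1}|X_l|$. So the number of slots is $2^{O(hc\log m)}=2^{O(\log^4m)}$, and $\widehat m\le2^{\log^5m}$. Call $K$ bad if some $K_\sigma\ge2^m-2^c$. By a union bound, at most a $2^{-m/2}$ fraction of the keys are bad. For a good key, \eqref{eq:slot} holds over the integers.

Given $s$, $x$, and arbitrary values $w_\sigma$, equation \eqref{eq:slot} determines the key entries one layer at a time. This proves \ref{M1}. Let $\widehat J$ consist of $J$ and the bits of the $w_{(l,\gamma,B)}$ with $B\subseteq J$. Then \ref{M2} is immediate.

\paragraph{One round of cancellation:}
Fix $J$. An \emph{$l$-term} is a function of $(s,K,x)$ of the form $g\cdot\chi_T(x)$, where
\[
T\subseteq J,\qquad|T|\le(15/16)^{l-1}m,
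\]
and $g$ is a real function of at most $m^{2l-1}$ variables from $X_l$. We call $|T|$ its degree.

\begin{lemma}\label{lem:round}
Let $l\le h$, and let $g\chi_T$ be an $l$-term of degree at least $4c$. There are a function $G$ of the coordinates $\widehat J$ and a sum $\Sigma$ of $(l+1)$-terms such that for all $s$, all $x$, and all good $K$,
\[
G(\varphi_{s,K}(x))=g\chi_T(x)+\Sigma(s,K,x).
\]
\end{lemma}
\begin{proof}
By linearity, we may assume that $g=\gamma_1\cdots\gamma_k$ is a product of literals over $X_l$, with $1\le k\le m^{2l-1}\le e$. Let $\rho$ be the largest odd integer with $\rho c\le|T|$. Then $\rho c>|T|-2c\ge|T|/2$. Choose disjoint $c$-element sets $B_1,\dots,B_\rho\subseteq T$.

For $i\in[\rho]$, consider the following function of the coordinates $\widehat J$:
\[
W_i=\frac1\kappa\,\bigl(w_{(l,\gamma_1,B_i)}\bigr)^{e-k+1}\prod_{r=2}^kw_{(l,\gamma_r,B_i)}.
\]
Substitute \eqref{eq:slot} for a good key. Then $W_i$ becomes a polynomial in $\ell(x_{B_i})$ of degree at most $e$, in which the coefficient of $\ell^e$ is $g/\kappa$. By \cref{lem:pte},
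\[
W_i=g\chi_{B_i}+p_i,\qquad\text{and so}\qquad\chi_{B_i}W_i=g+\chi_{B_i}p_i,
\]
where $p_i$ is a polynomial in $x_{B_i}$ of degree at most $3c/4$. The coefficients of $p_i$ depend only on $\gamma_1,\dots,\gamma_k$ and the $k$ key entries $K_{(l,\gamma_r,B_i)}$.

Let $\Maj$ be the multilinear real polynomial that computes the majority of $\rho$ bits. For $g\in\bits$ and real $y_1,\dots,y_\rho$, we have
\[
\Maj(g+y_1,\dots,g+y_\rho)=g+\sum_{\substack{I\subseteq[\rho]\\|I|>\rho/2}}\mu_{g,I}\prod_{i\in I}y_i
\]
for some constants $\mu_{g,I}$. To see this, set $y_i=0$ outside a set $I$ with $|I|<\rho/2$. What remains is multilinear and equals $g$ on $\{-g,1-g\}^I$, so it is identically $g$.

Now put $G=\chi_T\cdot\Maj(\chi_{B_1}W_1,\dots,\chi_{B_\rho}W_\rho)$. For good keys,
\[
G(\varphi_{s,K}(x))=g\chi_T+\sum_{|I|>\rho/2}\mu_{g,I}\ \chi_{T\setminus\bigcup_{i\in I}B_i}\prod_{i\in I}p_i.
\]
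Each summand is a polynomial in $x_T$ of degree at most
\[
|T|-\frac{|I|c}4\le|T|-\frac{\rho c}8\le\frac{15}{16}|T|.
\]
Its coefficients depend on at most $k+k\rho m\le km^2\le m^{2l+1}$ variables from $X_{l+1}$. Expanding it in characters gives a sum of $(l+1)$-terms.
\end{proof}

\paragraph{Verifying \ref{M3}:}
Expanding $f$ in characters writes $\one[s=s_0]f(x)$ as a sum of $1$-terms. For $l=1,\dots,h$ in turn, apply \cref{lem:round} to every $l$-term of degree at least $4c$. For good keys, this replaces the term by a function of $\varphi_{s,K}(x)_{\widehat J}$ and a sum of $(l+1)$-terms. Terms of degree less than $4c$ are left as they are. Every $(h+1)$-term has degree at most $(15/16)^hm\le1$. We thus obtain a function $G$ of the coordinates $\widehat J$ such that, for all $s$ and all good $K$,
\[
\one[s=s_0]f(x)=G(\varphi_{s,K}(x))+\bigl(\text{a sum of terms of degree less than }4c\bigr).
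\]
For fixed $s$ and $K$, the last sum is a polynomial in $x_J$ of degree less than $4c\le\log^3m$. \qed

\end{document}
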